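\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Qb}{{\mathbb Q}}
\newcommand{\Rb}{{\mathbb R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\allowdisplaybreaks

\begin{document}

\title{Shift embeddings and finite dynamical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a homeomorphism of a compact metrizable space embeds into the shift on $([0,1]^d)^{\mathbb Z}$ whenever its dynamical dimension, in the sense of Meyerovitch, is less than $d/2$. No freeness or marker hypothesis is needed, and the bound $d/2$ is optimal. It follows that a homeomorphism embeds into the shift over some finite-dimensional cube if and only if its dynamical dimension is finite, which answers a question of Meyerovitch. We also prove the sharp bound for free actions of ${\mathbb Z}^k$, and the characterization of embeddability for all actions of finitely generated virtually nilpotent groups.
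\end{abstract}

\maketitle

\section{Introduction}

In \cite{Mey26} Tom Meyerovitch attached to each continuous action of a countable group $G$ on a compact metrizable space $X$ a number $\dim (X,G)$, now called the dynamical dimension. His motivation was the problem of deciding which homeomorphisms embed equivariantly into the shift on $([0,1]^d)^\Zb$. For finite-dimensional spaces this problem was treated by Jaworski \cite{Jaw74} and, in the presence of periodic points, by Gutman \cite{Gut15}. Lindenstrauss and Weiss \cite{LinWei00} found that mean dimension is an obstruction in general, and Lindenstrauss \cite{Lin99} showed that an extension of an infinite minimal system embeds if its mean dimension is less than $d/36$. Gutman and Tsukamoto \cite{GutTsu20} raised this threshold to $d/2$, which is optimal by \cite{LinTsu14}. Their theorem was extended to $\Zb^k$-actions with the marker property by Gutman, Qiao, and Tsukamoto \cite{GQT19}, and to actions of amenable groups with the uniform Rokhlin property and comparison by Naryshkin \cite{Nar24} (see also \cite{GutLiu26}).

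These mean dimension theorems rely on cutting orbits into long pieces in a continuous way. That is not always possible, even for free systems \cite{TTY22}, and Dranishnikov and Levin \cite{DraLev25} constructed a free system of mean dimension zero which embeds into no cubical shift, disproving a conjecture from \cite{LinTsu14}. Meyerovitch then asked whether some other invariant of dimension type accounts for all obstructions to embeddability, and proposed $\dim (X,G)$ as a candidate. He showed that it is at most $d$ for subsystems of $([0,1]^d)^G$ and that it agrees with mean dimension for $\Zb^k$-actions with the marker property. In the other direction he showed that if $\dim (X,G)<d/2$ then there is a continuous equivariant map into $([0,1]^d)^G$ which is a measure isomorphism for every invariant measure, and that there is an embedding if the action is moreover distal. Further computations of the invariant were made by Shi \cite{Shi26}.

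In this note we answer Meyerovitch's question by showing that every homeomorphism with $\dim (X,\Zb )<d/2$ embeds into $([0,1]^d)^\Zb$ (Theorem~\ref{T-Z}). The same bound holds for free actions of $\Zb^k$ (Theorem~\ref{T-Zk}). For an arbitrary action of a finitely generated virtually nilpotent group, finiteness of the dynamical dimension is equivalent to embeddability into some cubical shift (Theorem~\ref{T-characterization}). For nonfree actions of $\Zb^k$ with $k\geq 2$ we only obtain the threshold $d/2^{k+1}$.

Our first step resembles the device used by Kerr and Li \cite{KerLi11} to handle Bernoulli actions with infinite entropy base. They discretize the base at two scales. The coarse atoms are made into disjoint closed subsets of $[0,1]$, so that a numerical value identifies its atom, and the count is arranged so that the size of the finer discretization drops out. We discretize a continuous function in a similar two-scale manner (Lemma~\ref{L-discretization}). A connected space cannot be cut up without leaving gaps, and to control these we use the covers of Kolmogorov and Ostrand \cite{Ost65}, as was done in \cite{Lev23,Mey26}. The outcome is a description of each orbit by arbitrarily many bits, but on average fewer than $d/2$ real parameters, per unit time.

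The real parameters may arrive in bursts, and this is the main difficulty. We spread them out by convolving with a Gaussian kernel of the form $t^{n^2 +\theta n}$. If two orbits that are far apart at time zero have the same image for arbitrarily small $t$, then passing to orders of magnitude produces a nonnegative function on $\Zb$ whose increments tend to $-\infty$, which is absurd. The passage to orders of magnitude is the basic step of tropical geometry \cite{MacStu15}. The choice of kernel was suggested by the superregular Toeplitz matrices of convolutional coding \cite{ANP13} and by sampling theorems for Gaussian generators \cite{GRS18}. Signal processing was first brought to the embedding problem, in a different form, in \cite{GutTsu20}.

We finish the introduction by fixing definitions and notation. Throughout, $X$ is a nonempty compact metrizable space with a compatible metric $\rho$, and $G$ is a countable amenable group acting on $X$ by homeomorphisms. For a finite open cover $\cV$ of $X$ we write $\ord (\cV ,x)$ for the number of members of $\cV$ containing $x$, minus one. The dynamical dimension is
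\[
\dim (X,G) = \sup_{\cU} \inf_{\cV} \sup_\mu \int_X \ord (\cV ,x)\, d\mu (x) ,
\]
where $\cU$ ranges over the finite open covers of $X$, $\cV$ over the finite open covers refining $\cU$, and $\mu$ over the $G$-invariant Borel probability measures on $X$. Supports of functions are closed, and $[d]$ means $\{ 1,\dots ,d\}$. For $f=(f_1 ,\dots ,f_d )\in C(X,\Rb^d )$ we put $\| f\| = \max_j \| f_j \|_\infty$ and define the equivariant map
\[
\Phi_f : X\to (\Rb^d )^G , \qquad \Phi_f (x) = (f(g^{-1} x))_{g\in G} .
\]
Given $\eta >0$, we say that $f$ is {\it $\eta$-separating} if $\Phi_f (x)\neq \Phi_f (y)$ whenever $\rho (x,y)\geq\eta$. By compactness this is an open condition on $f$. Consider the following statement.
\begin{enumerate}
\item[(S$_d$)] For every $f\in C(X,\Rb^d )$ and every sufficiently small $\eta >0$ there is an $\eta$-separating $f'\in C(X,\Rb^d )$ with $\| f-f' \| <\eta$.
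\end{enumerate}
The functions with values in $(0,1)^d$ are dense in $C(X,[0,1]^d )$. So by the Baire category theorem, (S$_d$) implies that the functions $f$ for which $\Phi_f$ is an embedding form a dense $G_\delta$ subset of $C(X,[0,1]^d )$.

\section{Results}\label{S-main}

We say that a family of subsets of $X$ {\it misses} a point if none of its members contains that point. Part (ii) of the following lemma is the form of the Kolmogorov--Ostrand construction found in Section~2 of \cite{Mey26}. We include the short proof. The important feature is that $\omega$ does not depend on $J$.

\begin{lemma}\label{L-families}
Let $D>\dim (X,G)$ and $\eta >0$. Then there is a bounded function $\omega : X\to \{ 0,1,2,\dots \}$ with the following properties.
\begin{enumerate}
\item[(i)] If $\{ F_n \}$ is a left F{\o}lner sequence for $G$, then for all large $n$ one has $\sum_{g\in F_n} \omega (gx)\leq D|F_n |$ for every $x\in X$.
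\item[(ii)] For every finite set $J$ there are finite families $\cC_j$ for $j\in J$, each consisting of pairwise disjoint nonempty closed sets of diameter less than $\eta$, such that every $x\in X$ is missed by $\cC_j$ for at most $\omega (x)$ indices $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a finite open cover $\cV$ by sets of diameter less than $\eta$ such that $\int \ord (\cV ,x)\, d\mu (x) <D$ for every invariant $\mu$. Take a partition of unity $\{ p_V \}_{V\in\cV}$ with $\supp p_V \subseteq V$, and set
\[
\omega (x) = |\{ V\in\cV : x\in\supp p_V \} | -1 .
\]
Then $\omega$ is upper semicontinuous and $\omega\leq\ord (\cV ,\cdot )$. If (i) failed at points $x_n$ for infinitely many $n$, then a weak$^*$ limit point $\mu$ of the corresponding measures $|F_n |^{-1} \sum_{g\in F_n} \delta_{gx_n}$ would be invariant and would satisfy $\int\omega\, d\mu\geq D$, a contradiction.

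For (ii), choose numbers $\tau_{j,V} \in (0,1/|\cV |)$ for $j\in J$ and $V\in\cV$ which together with $1$ are linearly independent over $\Qb$. Let $(q_V )_{V\in\cV}$ be a probability vector which vanishes off a set of $r+1$ indices. Then $q_V = \tau_{j,V}$ for at most $r$ pairs $(j,V)$. Indeed, each of the $r+1$ indices occurs in at most one such pair, no other index occurs, and $r+1$ pairs would express $1$ as a sum of some of the $\tau_{j,V}$. Since the simplex of probability vectors has finitely many faces and these are compact, there is a $\kappa >0$ such that the same bound holds for the number of pairs with $|q_V -\tau_{j,V} |<\kappa$.

Let $\cC_j$ consist of the nonempty sets of the form
\[
\{ x\in X : p_V (x)\geq\tau_{j,V} +\kappa \text{ for } V\in\cS \text{ and } p_V (x)\leq\tau_{j,V} -\kappa \text{ for } V\notin\cS \}
\]
where $\cS\subseteq\cV$. These are closed and pairwise disjoint. The choice $\cS =\emptyset$ gives the empty set, and so each member of $\cC_j$ lies in a member of $\cV$. If $\cC_j$ misses $x$ then $|p_V (x)-\tau_{j,V} |<\kappa$ for some $V$, and this happens for at most $\omega (x)$ indices $j$.
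\end{proof}

A direct count already yields embeddings with a nonoptimal constant.

\begin{lemma}\label{L-doubling}
Let $K\geq 1$. Suppose that there are nonempty finite sets $F_n \subseteq G$ such that $\{ F_n F_n^{-1} \}$ is a left F{\o}lner sequence and $|F_n F_n^{-1} |\leq K|F_n |$ for all $n$. If $\dim (X,G)<d/(2K)$ then {\rm (S$_d$)} holds.
\end{lemma}

\begin{proof}
Fix $D$ with $\dim (X,G)<D<d/(2K)$. Let $f\in C(X,\Rb^d )$ and $\eta >0$. Take $\eta' \in (0,\eta )$ such that each $f_j$ oscillates by less than $\eta /2$ on sets of diameter less than $\eta'$. Apply Lemma~\ref{L-families} to $D$ and $\eta'$, and take $F=F_n$ with $n$ so large that $\sum_{h\in FF^{-1}} \omega (hx)\leq DK|F|$ for all $x$. After translating $F$ on the right we may assume that it contains the identity. Take families $\cC_{s,j}$ indexed by $F\times [d]$ as in Lemma~\ref{L-families}(ii).

By a {\it $j$-cell} we mean a nonempty set $\bigcap_{s\in F} s^{-1} C_s$ with $C_s \in\cC_{s,j}$. The $j$-cells are closed, pairwise disjoint, and of diameter less than $\eta'$. By the Tietze extension theorem there is an $f'$ with $\| f-f' \| <\eta$ such that each $f_j'$ is constant on every $j$-cell and takes distinct values on distinct $j$-cells.

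Call $(g,j)\in F^{-1} \times [d]$ {\it bad} for $x$ if $gx$ lies in no $j$-cell. In that case there is an $s\in F$ such that $\cC_{s,j}$ misses $sgx$. The triple $(sg,s,j)$ determines $(g,j)$, and so the number of bad pairs is at most
\[
\sum_{h\in FF^{-1}} \omega (hx)\leq DK|F| < d|F|/2 .
\]
Thus for all $x,y\in X$ some pair $(g,j)$ is bad for neither. If $\Phi_{f'} (x)=\Phi_{f'} (y)$ then $gx$ and $gy$ lie in the same $j$-cell. Taking $s=g^{-1}$, we see that $x$ and $y$ lie in the same member of $\cC_{s,j}$, whence $\rho (x,y)<\eta$.
\end{proof}

We turn to the sharp bound. From here until the end of the proof of Lemma~\ref{L-free} we take $G=\Zb^k$, write the action as $(m,x)\mapsto T^m x$, and fix a number $D$ with
\[
\dim (X,\Zb^k )<D<d/2 .
\]
A {\it cube of side $\ell$} is a translate of $\{ 0,\dots ,\ell -1\}^k$ in $\Zb^k$.

\begin{lemma}\label{L-discretization}
Let $f\in C(X,\Rb^d )$ and $\eta >0$. Then there are a finite set $I=I_1 \sqcup\dots\sqcup I_d$, continuous functions $u_i : X\to [0,1]$ and real numbers $c_i$ for $i\in I$, and an $\ell\in\Nb$ such that
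\begin{enumerate}
\item[(i)] the $c_i$ are linearly independent over $\Qb$, and $\| f_j -\sum_{i\in I_j} c_i u_i \|_\infty <\eta$ for every $j\in [d]$,
\item[(ii)] each $\supp u_i$ has diameter less than $\eta$, and for every $x\in X$ there is an $i$ with $u_i (x)=1$,
\item[(iii)] for every $x\in X$ and every cube $\Lambda$ of side $\ell$ there are at most $D\ell^k$ pairs $(m,i)\in\Lambda\times I$ with $0<u_i (T^m x)<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin at the coarse scale. Take $\eta' \in (0,\eta )$ such that each $f_j$ oscillates by less than $\eta /3$ on sets of diameter less than $\eta'$. Apply Lemma~\ref{L-families} to $D$ and $\eta'$, and let $M$ be the maximum of the resulting function. Take an integer $n>M$ with $2M\| f\| /n<\eta /3$, and families $\cC_1 ,\dots ,\cC_n$ as in that lemma. For $q\in [n]$ and $C\in\cC_q$ pick a point $x_C \in C$ and an open set $U_{q,C} \supseteq C$ of diameter less than $\eta'$, in such a way that for each $q$ the sets $U_{q,C}$ are pairwise disjoint. Put $I_j = \{ (j,q,C) : q\in [n],\, C\in\cC_q \}$.

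Suppose that for each $i=(j,q,C)$ we have a continuous $u_i : X\to [0,1]$ which is $1$ on $C$ and $0$ off $U_{q,C}$. Then (ii) holds, since $n>M$. The sum $\sum_{C\in\cC_q} f_j (x_C )u_{(j,q,C)} (x)$ is always bounded by $\| f\|$ in absolute value, and it lies within $\eta /3$ of $f_j (x)$ unless $\cC_q$ misses $x$. Averaging over $q$ gives
\[
\bigg\| f_j - \sum_{q\in [n]} \sum_{C\in\cC_q} \frac{f_j (x_C )}{n} u_{(j,q,C)} \bigg\|_\infty \leq \frac{\eta}{3} + \frac{2M\| f\|}{n} < \frac{2\eta}{3} ,
\]
and a small perturbation of the coefficients yields (i).

To obtain (iii) we choose the $u_i$ using a finer scale. Take $\eta'' >0$ such that no set of diameter less than $\eta''$ meets both $C$ and $X\setminus U_{q,C}$, for any $q$ and $C\in\cC_q$. Apply Lemma~\ref{L-families} to $D$ and $\eta''$ to get a function $\omega$ and families $\cD_i$ for $i\in I$. For $i=(j,q,C)$ let $B_i$ be the union of $C$ with the members of $\cD_i$ that meet $C$, and let $A_i$ be the union of $X\setminus U_{q,C}$ with the remaining members of $\cD_i$. These two closed sets are disjoint, and so we may take $u_i$ to be $0$ on $A_i$ and $1$ on $B_i$. If $0<u_i (x)<1$ then $\cD_i$ misses $x$. This happens for at most $\omega (x)$ indices $i$, and (iii) now follows from Lemma~\ref{L-families}(i).
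\end{proof}

Given data as in Lemma~\ref{L-discretization}, set $O=\Zb^k \times [d]$ and $W=\Zb^k \times I$. These will index the equations and the unknowns of a linear system. The group $\Zb^k$ acts on both by translation in the first coordinate, which we write additively. For $\alpha =(m,i)\in W$ with $i\in I_j$ we put $h(\alpha )=(m,j)\in O$ and $c_\alpha =c_i$. We call a function $E:O\times W\to [0,\infty )$ {\it admissible} if
\begin{enumerate}
\item[(a)] $E(o+m,\alpha +m)=E(o,\alpha )$ for all $m\in\Zb^k$,
\item[(b)] $E(o,\alpha )=0$ if and only if $o=h(\alpha )$,
\item[(c)] $\sum_{\alpha\in W} 2^{-E(o,\alpha )} <\infty$ for every $o\in O$.
\end{enumerate}
For such an $E$ and $0<t\leq 1/2$ we define $f^t \in C(X,\Rb^d )$ by
\[
f^t_j (x) = \sum_{(m,i)\in W} c_i \, t^{E((0,j),(m,i))} u_i (T^m x) .
\]
As $t\to 0$ the function $f^t_j$ converges uniformly to $\sum_{i\in I_j} c_i u_i$, so that $\| f-f^t \| <\eta$ for small $t$. To prove (S$_d$) it is therefore enough to find an admissible $E$ such that $f^t$ is $\eta$-separating for all small $t$. The next lemma describes what happens when this fails.

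\begin{lemma}\label{L-limit}
Let $E$ be admissible, and suppose that there are arbitrarily small $t$ for which $f^t$ is not $\eta$-separating. Then there are points $x,y\in X$, a set $L\subseteq W$, and a function $v:W\to [0,\infty ]$ with the following properties.
\begin{enumerate}
\item[(i)] $v(0,i)=0$ for some $i\in I$, and $v$ takes only the values $0$ and $\infty$ off $L$.
\item[(ii)] $|L\cap (\Lambda\times I)|\leq 2D\ell^k$ for every cube $\Lambda$ of side $\ell$.
\item[(iii)] If $v(m,i)<\infty$ then $\supp u_i$ contains $T^m x$ or $T^m y$.
\item[(iv)] For $o\in O$ put
\[
\varphi (o)=\min_{\alpha\in W} \big( E(o,\alpha )+v(\alpha )\big) \in [0,\infty ) ,
\]
and let $R(o)$ be the set of all $\alpha$ attaining the minimum. Then $|R(o)|\geq 2$, and if $\varphi (o)=0$ then $R(o)$ meets $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $t_p \to 0$ and points $x_p ,y_p$ with $\rho (x_p ,y_p )\geq\eta$ and $\Phi_{f^{t_p}} (x_p )=\Phi_{f^{t_p}} (y_p )$. For $\alpha =(m,i)$ put $z_{p,\alpha} = u_i (T^m x_p )-u_i (T^m y_p )\in [-1,1]$. By (a) we have
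\begin{equation}\label{E-system}
\sum_{\alpha\in W} c_\alpha \, t_p^{E(o,\alpha )} z_{p,\alpha} =0 \qquad\text{for all } o\in O .
\end{equation}
By Lemma~\ref{L-discretization}(ii), for each $p$ there is an $i$ with $z_{p,(0,i)} =1$. Passing to a diagonal subsequence, we may assume that this $i$ does not depend on $p$, that $x_p \to x$ and $y_p \to y$, and that for every $\alpha$ the following two statements hold. First, the limit
\[
v(\alpha )=\lim_{p\to\infty} \frac{\log |z_{p,\alpha} |}{\log t_p}
\]
exists in $[0,\infty ]$, where the quotient is read as $\infty$ if $z_{p,\alpha} =0$. Second, either $z_{p,\alpha}$ is a fixed integer for all large $p$, or it is a noninteger for all large $p$. Let $L$ be the set of all $\alpha$ for which the latter occurs.

Property (i) is then clear, and (ii) follows by applying Lemma~\ref{L-discretization}(iii) to $x_p$ and $y_p$ for large $p$. If $v(m,i)<\infty$ then for all large $p$ the closed set $\supp u_i$ contains $T^m x_p$ or $T^m y_p$, which gives (iii).

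Fix $o\in O$. By (i) and (c), the minimum defining $\varphi (o)$ is finite and attained, and only finitely many $\alpha$ satisfy $E(o,\alpha )\leq\varphi (o)+1$. Writing $t^E =(2t)^E 2^{-E}$, we see that all the other terms of \eqref{E-system} contribute $O(t_p^{\varphi (o)+1} )$ in total. The term indexed by $\alpha$ has absolute value $t_p^{b_p}$, where $b_p \to E(o,\alpha )+v(\alpha )$. Hence there is a $\gamma >0$ such that
\[
\sum_{\alpha\in R(o)} c_\alpha \, t_p^{E(o,\alpha )} z_{p,\alpha} = O\big( t_p^{\varphi (o)+\gamma} \big) .
\]
This is impossible if the sum has just one term, and so $|R(o)|\geq 2$. Finally, suppose that $\varphi (o)=0$ and $R(o)\cap L=\emptyset$. Then every $\alpha\in R(o)$ satisfies $h(\alpha )=o$, and $z_{p,\alpha}$ is eventually constant with value $\pm 1$. The displayed sum is thus eventually a fixed signed sum of distinct numbers $c_i$. This is nonzero, which is again a contradiction.
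\end{proof}

In the situation of Lemma~\ref{L-limit}, a {\it balanced walk} in a set $W'\subseteq W$ is a sequence $o_0 ,\alpha_1 ,o_1 ,\dots ,\alpha_r ,o_r$ with $r\geq 1$ and $\varphi (o_0 )=\varphi (o_r )$, in which $\alpha_1 ,\dots ,\alpha_r$ are distinct elements of $W'$ and for every $s$ we have $o_{s-1} \neq o_s$ and $\alpha_s \in R(o_{s-1} )\cap R(o_s )$. Each step of such a walk satisfies
\begin{equation}\label{E-step}
\varphi (o_s )-\varphi (o_{s-1} ) = E(o_s ,\alpha_s )-E(o_{s-1} ,\alpha_s ) .
\end{equation}
When there are no balanced walks, each equation uses up a nonintegral unknown of its own. This is what will make the final count independent of the size of $I$.

\begin{lemma}\label{L-injection}
In the situation of Lemma~\ref{L-limit}, suppose that there is no balanced walk in $W'\subseteq W$. Then there is an injection $\iota : \{ o\in O : R(o)\subseteq W' \} \to L$ such that $\iota (o)\in R(o)$ for all $o$.
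\end{lemma}

\begin{proof}
Form the bipartite graph on $O\sqcup W'$ in which $o$ is joined to $\alpha$ when $\alpha\in R(o)$. By hypothesis this graph has no cycles, and no component contains two zeros of $\varphi$. In each component meeting $O$ choose a root in $O$, taking it to be the zero of $\varphi$ if there is one.

Suppose that $\alpha\in W'\setminus L$ is not isolated. Then $v(\alpha )$ is finite and hence zero, so that $\varphi (h(\alpha ))=0$ and $\alpha\in R(h(\alpha ))$. Thus $h(\alpha )$ is the root of its component and is the parent of $\alpha$. In particular, the children of a vertex $o$ with $\varphi (o)>0$ all belong to $L$.

Now let $R(o)\subseteq W'$. If $\varphi (o)>0$, let $\iota (o)$ be any child of $o$. There is one because $|R(o)|\geq 2$. If $\varphi (o)=0$, let $\iota (o)$ be any element of $R(o)\cap L$. This is also a child of $o$, because $o$ is a root. Since no vertex has two parents, $\iota$ is injective.
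\end{proof}

\begin{lemma}\label{L-Z}
If $k=1$ then {\rm (S$_d$)} holds.
\end{lemma}

\begin{proof}
Let $f\in C(X,\Rb^d )$ and $\eta >0$, and apply Lemma~\ref{L-discretization}. Identify $O$ with $\Zb$ via $(n,j)\mapsto dn+j$. Fix an irrational number $\tau$ and distinct numbers $\theta_i \in (0,1)\cap (\tau +\Qb )$ for $i\in I$. For $\alpha =(m,i)$ put
\[
E(o,\alpha ) = (o-h(\alpha ))^2 + \theta_i (o-h(\alpha )) .
\]
Then $E$ is admissible. We suppose that the hypothesis of Lemma~\ref{L-limit} holds and derive a contradiction.

The function $\lambda (\alpha )=2h(\alpha )-\theta_i$ is injective on $W$, and $E(o,\alpha )$ differs from $o^2 -\lambda (\alpha )o$ by a quantity depending only on $\alpha$. If $\alpha\in R(o)$ and $\alpha' \in R(o' )$, then adding the two minimality inequalities gives $(\lambda (\alpha' )-\lambda (\alpha ))(o'-o)\geq 0$. Thus
\begin{equation}\label{E-monotone}
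o<o' ,\ \ \alpha\in R(o),\ \ \alpha' \in R(o' ) \quad\Longrightarrow\quad \lambda (\alpha )\leq\lambda (\alpha' ) .
\end{equation}

We claim that there is no balanced walk in $W$. Given one, summing \eqref{E-step} shows that $\tau (o_r -o_0 )$ is rational. Hence $o_r =o_0$, and in particular $r\geq 2$. Read the walk cyclically and choose $s$ with $o_s$ minimal. Each of the two distinct elements $\alpha_s$ and $\alpha_{s+1}$ belongs to $R(o_s )$ and also to $R(o' )$ for some $o'>o_s$. Applying \eqref{E-monotone} twice gives $\lambda (\alpha_s )=\lambda (\alpha_{s+1} )$, contradicting the injectivity of $\lambda$.

Lemma~\ref{L-injection} therefore provides an injection $\iota :\Zb\to L$ with $\iota (o)\in R(o)$. Put $h_o =h(\iota (o))$. By \eqref{E-monotone} the sequence $h_o$ is nondecreasing. So for $o\geq 0$ the first coordinates of $\iota (0),\dots ,\iota (o)$ lie in an interval of at most $(h_o -h_0 )/d+2$ integers, and Lemma~\ref{L-limit}(ii) gives
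\[
o+1\leq 2D\bigg( \frac{h_o -h_0}{d} +2+\ell \bigg) .
\]
Since $2D<d$, it follows that $h_o -o\to\infty$ as $o\to\infty$. On the other hand,
\[
\varphi (o+1)-\varphi (o) \leq E(o+1,\iota (o))-E(o,\iota (o)) \leq 2(o-h_o )+2 .
\]
Thus $\varphi (o)\to -\infty$, whereas $\varphi\geq 0$.
\end{proof}

In higher rank we replace the last step by the following fact about convex functions. Here $|\cdot |$ denotes the Euclidean norm when applied to a vector.

\begin{lemma}\label{L-convex}
Let $\Psi :\Rb^k \to\Rb$ be a convex function with $0\leq\Psi (y)\leq |y|^2$ for all $y$. For $n\in\Zb^k$ put
\[
M(n)=\{ m\in\Zb^k : \Psi (y)\geq\Psi (n)+2\langle y-n,m\rangle -1 \text{ for all } y\in\Rb^k \}
\]
and $w(n)=\sum_{q=1}^k \sup_{m,m'\in M(n)} |m_q -m_q' |$, with $w(n)=0$ if $M(n)$ is empty. Let $\varepsilon >0$ and $\ell\in\Nb$. Then there is a nonempty finite set $\Omega\subseteq\Zb^k$ such that $\sum_{n\in\Omega} w(n)\leq 10k^3 |\Omega |$ and $\bigcup_{n\in\Omega} M(n)$ is covered by at most $(1+\varepsilon )|\Omega |/\ell^k$ cubes of side $\ell$.
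\end{lemma}

\begin{proof}
The convex functions $y\mapsto p^{-2} \Psi (py)$ for $p\in\Nb$ are locally uniformly bounded. So a subsequence converges locally uniformly to a convex function $\Psi_\infty$ with $0\leq\Psi_\infty (y)\leq |y|^2$. By Alexandrov's theorem \cite[Sects.\ 6.3 and 6.4]{EvaGar92}, for almost every $y_0$ there is a positive semidefinite matrix $A(y_0 )$ such that $\Psi_\infty (y_0 +y)-\langle A(y_0 )y,y\rangle$ agrees with an affine function of $y$ up to $o(|y|^2 )$. Moreover, the distributional Laplacian of $\Psi_\infty$ is a positive measure whose absolutely continuous part has density $2\tr A(\cdot )$.

Take $\gamma\in (0,1)$ with $(1+\gamma )^k <1+\varepsilon$. If $\tr A(\cdot )>k(1+\gamma )$ almost everywhere, then $\Psi_\infty (y)-(1+\gamma )|y|^2$ is subharmonic, which is impossible because it has a strict maximum at the origin. So we can fix $y_0$ such that $A=A(y_0 )$ has trace at most $k(1+\gamma )$. Then $\| A\|\leq 2k$, and $\det A<1+\varepsilon$ by the inequality of arithmetic and geometric means. Choose $\sigma\in (0,1)$ such that the closed $(k+3)\sigma$-neighbourhood of $A([-1,1]^k )$ has volume at most $(1+\varepsilon )2^k$.

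Now undo the scaling on a small cube about $y_0$. Moving the centre to a nearest lattice point only alters the affine part of the expansion. We thus obtain an integer $r$ with $\sigma r\geq\sqrt{k}\,\ell$, along with $n_0 \in\Zb^k$, $a\in\Rb$, and $b\in\Rb^k$, such that the convex function $\Theta (y)=\Psi (n_0 +y)-a-2\langle b,y\rangle$ satisfies
\begin{equation}\label{E-quadratic}
|\Theta (y)-\langle Ay,y\rangle |\leq\sigma^2 r^2 \qquad\text{for all } y\in [-2r,2r]^k .
\end{equation}
Put $\Omega =n_0 +\{ -r,\dots ,r\}^k$.

Let $n=n_0 +y\in\Omega$ and $m\in M(n)$, and let $\xi$ be a unit vector. Testing the definition of $M(n)$ at $n+\sigma r\xi$ and using \eqref{E-quadratic}, we get
\[
2\sigma r\langle \xi ,m-b-Ay\rangle \leq (\| A\| +2)\sigma^2 r^2 +1\leq (2k+3)\sigma^2 r^2 .
\]
Hence $|m-b-Ay|\leq (k+2)\sigma r$. The sets $m+[0,\ell )^k$ with $m\in\ell\Zb^k$ which meet $\bigcup_{n\in\Omega} M(n)$ are therefore contained in the closed $(k+3)\sigma r$-neighbourhood of $b+A([-r,r]^k )$. Their number is thus at most $(1+\varepsilon )(2r)^k /\ell^k \leq (1+\varepsilon )|\Omega |/\ell^k$.

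Let $e_1 ,\dots ,e_k$ be the standard basis. Testing the definition of $M(n)$ at $n\pm e_q$ gives
\[
w(n_0 +y)\leq k+\frac12 \sum_{q=1}^k \big( \Theta (y+e_q )-2\Theta (y)+\Theta (y-e_q )\big) .
\]
By \eqref{E-quadratic} we have $|\Theta |\leq 9k^2 r^2$ on $[-2r,2r]^k$. Along a line of $\{ -r,\dots ,r\}^k$ in the direction $e_q$, the second differences in that direction telescope to the sum of the two outward increments of $\Theta$ at the ends. By convexity each of these is at most $18k^2 r^2 /r$, and so their sum is at most $18k^2 (2r+1)$. Therefore $\sum_{n\in\Omega} w(n)\leq (k+9k^3 )|\Omega |\leq 10k^3 |\Omega |$.
\end{proof}

\begin{lemma}\label{L-free}
If the action of $\Zb^k$ is free then {\rm (S$_d$)} holds.
\end{lemma}

\begin{proof}
Choose $N\in\Nb$ and $\varepsilon >0$ such that
\begin{equation}\label{E-choice}
d(1-10k^3 /N)>2D(1+\varepsilon ) .
\end{equation}
By freeness and compactness there is a $\delta >0$ such that $\rho (x,T^g x)\geq\delta$ for all $x\in X$ and all $g$ with $0<\| g\|_\infty \leq 2N$. Let $\eta >0$ be so small that $\rho (x,y)<\eta$ implies $\rho (T^g x,T^g y)<\delta /2$ whenever $\| g\|_\infty \leq 2N$. Let $f\in C(X,\Rb^d )$ and apply Lemma~\ref{L-discretization}.

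Define $\theta :O\times I\to [0,1)$ by setting $\theta (h(0,i),i)=0$ for each $i$ and choosing all remaining values in $(0,1)$ so that together with $1$ they are linearly independent over $\Qb$. For $o=(n,j)$ put
\[
E(o,(m,i)) = |n-m|^2 +\theta (o-m,i) .
\]
Then $E$ is admissible. We again suppose that the hypothesis of Lemma~\ref{L-limit} holds, take $x$, $y$, $L$, and $v$ as given there, and derive a contradiction.

Let $\Lambda$ be a cube of side $N$. We claim that there is no balanced walk in $\Lambda\times I$. Set
\begin{align*}
P&=\{ (m,i)\in\Lambda\times I : T^m x\in\supp u_i \} ,\\
Q&=\{ (m,i)\in\Lambda\times I : T^m y\in\supp u_i \} .
\end{align*}
Since the supports have diameter less than $\eta$, each $i$ occurs at most once in $P$ and at most once in $Q$. Furthermore, suppose that $(m,i),(m',i')\in P$ and $(m+g,i),(m'+g',i')\in Q$. Then both $T^{m'+g} y$ and $T^{m'+g'} y$ are at distance less than $\delta /2$ from $T^{m'} x$, and so $g=g'$.

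Suppose that $o_0 ,\alpha_1 ,\dots ,\alpha_r ,o_r$ is a balanced walk in $\Lambda\times I$. Write $\alpha_s =(m_s ,i_s )$, $a_s =o_s -m_s$, and $b_s =o_{s-1} -m_s$. Then $a_s \neq b_s$, and $\alpha_s \in P\cup Q$ by Lemma~\ref{L-limit}(iii). By \eqref{E-step},
\[
\varphi (o_s )-\varphi (o_{s-1} ) \in \theta (a_s ,i_s )-\theta (b_s ,i_s )+\Zb .
\]
Consequently, if $S\subseteq [r]$ satisfies $\sum_{s\in S} (\varphi (o_s )-\varphi (o_{s-1} ))=0$, then
\begin{equation}\label{E-cancel}
\sum_{s\in S,\ i_s =i} (1_{a_s} -1_{b_s} )=0 \qquad\text{for every } i\in I ,
\end{equation}
where $1_a$ is the indicator function of the point $a\in O$. Indeed, linear independence shows that the left side vanishes off the single point $h(0,i)$, and its values sum to zero. In particular, no $i$ occurs exactly once among the $i_s$ for $s\in S$.

Apply this first with $S=[r]$. The steps then fall into pairs $\{ s,s' \}$ with $i_s =i_{s'}$, $\alpha_s \in P\setminus Q$, and $\alpha_{s'} \in Q\setminus P$. We have $m_{s'} =m_s +g$ for some $g\neq 0$ which does not depend on the pair. By \eqref{E-cancel} we also have $a_{s'} =b_s$ and $b_{s'} =a_s$, that is, $o_{s'} =o_{s-1} +g$ and $o_{s'-1} =o_s +g$. Putting $S'=\{ s:\alpha_s \in P\}$ and $\zeta =\sum_{s\in S'} (1_{o_s} -1_{o_{s-1}} )$, we obtain
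\[
\zeta -\zeta (\,\cdot -g) = 1_{o_r} -1_{o_0} .
\]
The function $\zeta$ is integer-valued and finitely supported, and its values sum to zero. If it were nonzero, then its positive and negative parts would each contribute at least $2$ to the $\ell^1$-norm of the left side, whereas the right side has norm at most $2$. So $\zeta =0$, and hence $\sum_{s\in S'} (\varphi (o_s )-\varphi (o_{s-1} ))=0$. But $S'$ is nonempty and the $i_s$ for $s\in S'$ are distinct, contradicting \eqref{E-cancel}. This proves the claim.

Now define, for $z\in\Rb^k$,
\[
\Psi (z) = |z|^2 -\inf_{(m,i)\in W} \big( |z-m|^2 +v(m,i)\big) = \sup_{(m,i)\in W} \big( 2\langle z,m\rangle -|m|^2 -v(m,i)\big) .
\]
This function is convex, and $0\leq\Psi (z)\leq |z|^2$ because $v\geq 0$ and $v(0,i)=0$ for some $i$. If $(m,i)\in R(n,j)$ then, as $0\leq\theta <1$, the affine function indexed by $(m,i)$ comes within $1$ of the supremum at $z=n$. In the notation of Lemma~\ref{L-convex} we thus have $R(n,j)\subseteq M(n)\times I$. Take $\Omega$ as in that lemma. By Lemma~\ref{L-limit}(ii), the set $L'$ of elements of $L$ with first coordinate in $\bigcup_{n\in\Omega} M(n)$ satisfies $|L'|\leq 2D(1+\varepsilon )|\Omega |$.

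Consider the $N^k$ translates of the standard tiling of $\Zb^k$ by cubes of side $N$. For each $n$, the proportion of these for which $M(n)$ is not contained in a single tile is at most $w(n)/N$. Hence there is one tiling for which $M(n)$ is contained in a single tile for at least $(1-10k^3 /N)|\Omega |$ points $n\in\Omega$. Apply Lemma~\ref{L-injection} to $\Lambda\times I$ for every tile $\Lambda$. The resulting injections have disjoint ranges, and together they map the $d$ elements $(n,j)$ above each such $n$ injectively into $L'$. Therefore
\[
d(1-10k^3 /N)|\Omega |\leq 2D(1+\varepsilon )|\Omega | ,
\]
contradicting \eqref{E-choice}.
\end{proof}

Lemma~\ref{L-Z} and the Baire category argument from the introduction give our main result. For systems with the marker property, where the dynamical dimension equals the mean dimension \cite{Mey26}, it recovers the embedding theorem of \cite{GutTsu20,GQT19}. The distal case is due to Meyerovitch \cite{Mey26}.

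\begin{theorem}\label{T-Z}
Let $\Zb$ act continuously on a compact metrizable space $X$, and let $d\in\Nb$ satisfy $\dim (X,\Zb )<d/2$. Then the functions $f$ for which $\Phi_f :X\to ([0,1]^d )^\Zb$ is an embedding form a dense $G_\delta$ subset of $C(X,[0,1]^d )$.
\end{theorem}

The strict inequality cannot be relaxed for any $d$. Lindenstrauss and Tsukamoto \cite{LinTsu14} constructed an infinite minimal system of mean dimension $d/2$, and hence of dynamical dimension $d/2$, which does not embed into $([0,1]^d )^\Zb$.

The next result follows in the same way from Lemma~\ref{L-free}. The existence of an embedding was proved by Gutman, Qiao, and Tsukamoto \cite{GQT19} under the marker property, which is strictly stronger than freeness \cite{TTY22}.

\begin{theorem}\label{T-Zk}
Let $\Zb^k$ act freely and continuously on a compact metrizable space $X$, and let $d\in\Nb$ satisfy $\dim (X,\Zb^k )<d/2$. Then the functions $f$ for which $\Phi_f :X\to ([0,1]^d )^{\Zb^k}$ is an embedding form a dense $G_\delta$ subset of $C(X,[0,1]^d )$.
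\end{theorem}

We conclude with the characterization of shift embeddability, which was obtained in \cite{Mey26} for distal actions. Following \cite{KerLi11}, we call a partition of unity in $C(X)$ {\it dynamically generating} if its translates generate $C(X)$ as a unital $C^*$-algebra. It is shown in \cite{KerLi11} that infinite base entropy prevents a Bernoulli action of a sofic group from having a generating partition of finite entropy. Condition (3) below identifies the exact obstruction to finite generation in the topological setting.

\begin{theorem}\label{T-characterization}
Let $G$ be a finitely generated virtually nilpotent group acting continuously on a compact metrizable space $X$. Then the following are equivalent:
\begin{enumerate}
\item[(1)] $\dim (X,G)<\infty$,
\item[(2)] $X$ embeds equivariantly into $([0,1]^d )^G$ for some $d\in\Nb$,
\item[(3)] $C(X)$ contains a finite dynamically generating partition of unity.
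\end{enumerate}
When these conditions hold and $G=\Zb$, the least possible $d$ in {\rm (2)} satisfies
\[
\dim (X,\Zb )\leq d\leq\lfloor 2\dim (X,\Zb )\rfloor +1 .
\]
\end{theorem}

\begin{proof}
By the Stone--Weierstrass theorem, a finite partition of unity is dynamically generating precisely when its translates separate the points of $X$. Thus (3) implies (2). Conversely, if $\Phi_f$ is an embedding into $([0,1]^d )^G$, then the functions $f_1 /d,\dots ,f_d /d$ and $1-\sum_j f_j /d$ witness (3).

Every subsystem of $([0,1]^d )^G$ has dynamical dimension at most $d$ \cite{Mey26}. Hence (2) implies (1), and together with Theorem~\ref{T-Z} this also gives the final assertion.

To see that (1) implies (2), let $B_n$ be the ball of radius $n$ with respect to a finite symmetric generating set. By \cite{Bas72} there are $r\geq 0$ and $C\geq 1$ such that $C^{-1} n^r \leq |B_n |\leq Cn^r$ for all $n\in\Nb$. So $|B_n B_n^{-1} |=|B_{2n} |\leq 2^r C^2 |B_n |$. Moreover $\liminf_n |B_{2n+2} |/|B_{2n} |=1$, so that some subsequence of $\{ B_{2n} \}$ is a left F{\o}lner sequence. Now apply Lemma~\ref{L-doubling}. For $G=\Zb^k$ one can use cubes instead and take $K=2^k$ in that lemma, which gives the threshold $d/2^{k+1}$ stated in the introduction.
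\end{proof}

\end{document}
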